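# Growth of Sobolev norms for the cubic Schrödinger equation on every flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every flat torus of dimension at least two, and for every $s>1$, the defocusing cubic Schrödinger equation has smooth solutions that start arbitrarily small in $H^s$ and become arbitrarily large. In dimension two this was known only for a measure-zero family of tori. We use the amplitudes of finitely many low modes as frequency parameters. They create the resonances that the torus lacks and remove those that would disrupt the transfer of energy.

## 1. Introduction

Let $\mathbb T$ be a flat torus of dimension $d\ge2$, with frequency lattice $\Gamma\subset\mathbb R^d$. Consider
$$i\partial_tu=-\Delta u+|u|^2u,\qquad u=\sum_{k\in\Gamma}u_ke^{ik\cdot x},\tag{1}$$
and put $\|u\|_s^2=\sum_k(1+|k|)^{2s}|u_k|^2$.

**Theorem.** *For every flat torus of dimension $d\ge2$, every $s>1$ and all $\delta,K>0$, there are a global smooth solution of (1) and a time $T>0$ such that*
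$$\|u(0)\|_s<\delta,\qquad \|u(T)\|_s>K.$$

### Previous results

On the square torus this is the theorem of Colliander, Keel, Staffilani, Takaoka and Tao [4]. Guardia and Kaloshin [11] estimated the time. Chen [3] recently constructed unbounded orbits, also on the square torus. These constructions use rectangles in $\Gamma$, which are the four-wave resonances.

On a rectangular torus with irrational squared aspect ratio, the resonance relation splits into two one-dimensional relations. Staffilani and Wilson [14] observed that the strategy of [4] then fails. The best results for such tori are due to Giuliani and Guardia [8]:

- For almost every aspect ratio, the $H^s$ norm can grow by any prescribed factor, from data that are not required to be small in $H^s$.
- Growth from arbitrarily small to arbitrarily large norm occurs for a set of very well approximable ratios. This set has measure zero and Hausdorff dimension $1/(1+s)$.

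A generic flat torus has no rectangles at all. Under a Diophantine condition on the torus, Bernier and Camps [1] proved long-time stability of most small solutions. I know of no earlier growth result for generic flat tori.

The theorem removes every assumption on the torus. It gives arbitrarily large finite growth. It does not give an unbounded orbit or an explicit bound on $T$.

### Method

Faou, Gauckler and Lubich [6, 7] prove long-time stability of plane waves by using the amplitude of the solution as a parameter. The amplitude shifts the frequencies, and derivative estimates show that most amplitudes make the shifted frequencies non-resonant. See also [12].

We use this idea in both directions. Some amplitudes are fixed so that a chain of interactions becomes exactly resonant. One further amplitude is chosen outside a small set, so that the competing interactions are non-resonant.

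Two other ideas have precedents. Diophantine approximation of the torus is used in [8]. Chen [3] couples the sides of right triangles through harmonics of a one-dimensional solution, including five-mode harmonics, and tunes them by the actions. Our triangles are only approximately right, and their energy defects tend to infinity. The harmonics must supply these defects, and accidental resonances must be controlled in an arbitrary lattice.

### Reduction

Solutions with Fourier support in a sublattice keep that support, so we may assume $d=2$. Smooth data then give global smooth solutions by the Brezis–Gallouët argument [2].

Identify $\mathbb R^2$ with $\mathbb C$, and let a dot denote the Euclidean product. After rotation and scaling, $\Gamma=\mathbb Z+\tau\mathbb Z$ with $\operatorname{Im}\tau>0$. If $\tau\in\mathbb Q(i)$, then $\Gamma$ contains a square lattice and [4] applies. **We assume $\tau\notin\mathbb Q(i)$.**

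## 2. A normal form

Let $\Lambda=\mathbb Z+N'\tau\mathbb Z$ for a positive integer $N'$. This lattice is a union of horizontal rows, and we call the row $\mathbb Z$ the *axis*. Constants in this section do not depend on $N'$.

On $\Lambda$, equation (1) reads $i\dot z_k=\partial H/\partial\bar z_k$, where
$$H=H_0+\tfrac12\sum_{k^1-k^2+k^3-k^4=0}z_{k^1}\bar z_{k^2}z_{k^3}\bar z_{k^4},\qquad H_0=\sum_k|k|^2|z_k|^2.$$

For a finitely supported $\nu\in\mathbb Z^\Lambda$, write $z^\nu=\prod z_k^{\nu_k}$, with negative powers read as powers of $\bar z_k$. Every monomial is some $z^\nu$ times a product of actions $I_k=|z_k|^2$, and we call $\nu$ its *exponent*. Unit vectors are denoted by $e_k$, and $|\nu|=\sum|\nu_k|$. The *charge*, *momentum* and *energy* of $\nu$ are
$$\sum\nu_k,\qquad \pi(\nu)=\sum\nu_kk,\qquad \Omega(\nu)=\sum\nu_k|k|^2.$$

A real series $F=\sum_{n\ge4}F_n$ is *admissible* if its monomials have zero charge and momentum, and the coefficients of $F_n$, written as a sum over ordered $n$-tuples, are bounded by $C^n$.

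For a weight $w(k)=(1+|k|/R)^\sigma$ with $R\ge1$ and $\sigma\ge0$, put $\|z\|_w=\|wz\|_{\ell^2}$. Young's inequality bounds the Hamiltonian vector field, uniformly in $R$:
$$\|X_{F_n}(z)\|_w\le C_\sigma^n\|z\|_{\ell^1}^{n-2}\|z\|_w.\tag{2}$$

In a Poisson bracket, momentum conservation determines the contracted mode. So the coefficients of $\{F_n,G_m\}$ are bounded by $2nm$ times the product of the two coefficient bounds. Let $\chi$ be a homogeneous polynomial with time-one flow $\phi_\chi$, and suppose that $\chi$ and $\{H_0,\chi\}$ are admissible. The Lie series then shows that $(H_0+F)\circ\phi_\chi-H_0$ is admissible whenever $F$ is.

We use the integrability of the one-dimensional equation in the following form.

**Birkhoff coordinates** ([9]; for $\ell^1$ see [13] and [10, §3]). *Near $0$ in $\ell^1(\mathbb Z)$ there is a real-analytic symplectic map $\Psi(z)=z+O(\|z\|^3)$, also analytic near $0$ in the energy space, such that $H\circ\Psi$ depends only on the actions. The mass and momentum of $\Psi(z)$ are $\sum I_k$ and $\sum kI_k$.*

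Consequently $\Psi$ commutes with phase rotations and translations. A monomial $\mu$ with exponent $\ell$ therefore occurs in $\Psi$ only if $\ell$ has charge one, and only in the component $\pi(\ell)$. Denote its coefficient by $\psi[\mu]$. By analyticity on $\ell^1$, these coefficients are bounded in each degree.

Fix an even $r\ge8$ and $\gamma\in(0,1)$. Call a monomial *resonant* if $|\Omega|<\gamma$.

**Proposition 1.** *There is a symplectic map $\Phi$ near $0$ in $\ell^1(\Lambda)$ with $H\circ\Phi=H_0+Z+\mathcal R$, such that:*

1. *$Z$ is an admissible polynomial of degree at most $r$, and all its monomials are resonant. Its quartic part is the resonant quartic part of $H$.*
2. *Every monomial of $Z$ involving only axis modes is a product of actions.*
3. *For small $\|z\|_{\ell^1}$,*
$$\|\Phi(z)-z\|_w\lesssim\|z\|_{\ell^1}^2\|z\|_w,\qquad \|X_{\mathcal R}(z)\|_w\lesssim\|z\|_{\ell^1}^{r}\|z\|_w.$$

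*Proof.* First we match $\Psi$ by a composition of flows. Suppose such a composition $\Phi'$ agrees with $\Psi$ below degree $n-1$. The map $\Phi'^{-1}\circ\Psi$ is symplectic, so its term of degree $n-1$ is $X_\chi$ for an admissible $\chi$ of degree $n$.

The degree $n$ part of $H\circ\Psi$ equals $\{H_0,\chi\}$ plus that of $H\circ\Phi'$. It contains only monomials with $\Omega=0$, while $\{H_0,\chi\}$ contains none. Hence $\{H_0,\chi\}$ has bounded coefficients, and we may replace $\Phi'$ by $\Phi'\circ\phi_\chi$.

This yields a map $\Phi_0$ agreeing with $\Psi$ through degree $r-1$. Extend it by the identity off the axis, and put $H'=H\circ\Phi_0$.

Next, for $n=4,6,\dots,r$, remove the non-resonant monomials of degree $n$ by the usual Lie transform. The generator is obtained by dividing their coefficients by $\pm i\Omega$, so it is admissible. Each of its monomials has an off-axis factor, hence at least two by momentum conservation. These transforms therefore leave the axis part of $H'$ unchanged. Part 3 follows from (2). ∎

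**Lemma 2.** *Let $Q$ be large. Suppose $h=k+k'$, where $h,k,k'$ are off the axis and their real parts have modulus at least $Q^6$. Let $\mu$ be a monomial in axis modes of size $O(Q)$, with charge one and momentum zero. If $z_h\bar z_k\bar z_{k'}\mu$ is resonant and has degree at most $r$, its coefficient in $Z$ is*
$$2\psi[\mu]+O(Q^{-6}).$$
*The factor $2$ is omitted if $k=k'$.*

*Proof.* The main term is the coefficient in $H'$. We estimate the effect of the second sequence of transforms.

Each coefficient produced there is a sum of $O(1)$ terms indexed by trees. The vertices are monomials of $H'-H_0$, and the edges are the contractions in Poisson brackets. The energy of a tree is the sum of the energies of its vertices. A tree with more than one vertex contains a non-resonant subtree, coming from a generator.

Write $\langle x\rangle=1+|x|$, and let $B$ be the largest $\langle\Omega\rangle$ among the vertices. We claim that terms of Hamiltonians are $O(\langle\Omega\rangle/B)$ and terms of generators are $O(1/B)$. The first bound implies the second on division by $\Omega$. The first is preserved by brackets with generators, because
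$$\frac{\langle\Omega_1\rangle}{B_1B_2}\lesssim\frac{\langle\Omega_1+\Omega_2\rangle}{\max(B_1,B_2)}.$$
Here we used $\langle\Omega_i\rangle\lesssim B_i$ and $\langle\Omega_1\rangle\le\langle\Omega_1+\Omega_2\rangle\langle\Omega_2\rangle$. Thus resonant terms are $O(1/B)$.

In a tree for our monomial, the off-axis modes lie on the three paths joining the factors $h,k,k'$ to one branch vertex. Up to sign, they differ from $h,k,k'$ by integers of size $O(Q)$. All other modes lie on the axis and have size $O(Q)$.

A vertex with exactly two off-axis factors therefore has $|\Omega|\gtrsim Q^6$, unless those factors form an action. In the first case the term is $O(Q^{-6})$. In the second case the vertex is a product of two actions, because $\Phi_0$ preserves the mass on the axis. Vertices with no off-axis factor are also products of actions.

In every remaining tree, all vertices except the branch vertex have zero energy. Every subtree is then resonant, so the tree has only one vertex. ∎

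## 3. A model for the transfer

Let $M=2m-1$ and $g_0=g_{M+1}=0$. Consider
$$\begin{aligned}
iA_n'&=g_nA_{n-1}P_n+g_{n+1}A_{n+1}\bar P_{n+1}&&(0\le n\le M),\\
iP_n'&=g_nA_n\bar A_{n-1}&&(1\le n\le M),
\end{aligned}\tag{3}$$
with $A_0(0)=1$, and $A_n(0)=0$, $P_n(0)=3$ for $n\ge1$.

**Lemma 3.** *We have $|A_n|\le1$ and $|P_n|\le3$. If each $g_n$ is sufficiently close to $\sqrt{\min(n,2m-n)}$, then $\sum_{n\ge m}|A_n|^2>1/4$ at some time $T_*>0$.*

*Proof.* Put $a_n=|A_n|^2$. The equations conserve $\sum a_n=1$ and $|P_n|^2+\sum_{l\ge n}a_l=9$. Set $|P_0|^2=8$ and $X=\sum na_n$.

We have $X'=2\sum g_n\operatorname{Im}(\bar A_nA_{n-1}P_n)$. On differentiating again, the terms containing $g_ng_{n+1}$ cancel, and
$$\begin{aligned}
\tfrac12X''&=\sum g_n^2\big(|P_n|^2(a_{n-1}-a_n)-a_{n-1}a_n\big)\\
&\ge\sum(g_{n+1}^2-g_n^2)\big(|P_n|^2+\tfrac12a_n\big)a_n.
\end{aligned}$$
The inequality uses $|P_{n+1}|^2=|P_n|^2+a_n$ and $a_n^2-a_na_{n+1}\ge(a_n^2-a_{n+1}^2)/2$.

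The middle factor lies in $[8,9]$. For $g_n^2=\min(n,2m-n)$, the first factor is $1$ when $n<m$ and $-1$ when $n\ge m$. If $\sum_{n\ge m}a_n\le1/4$ at all positive times, then $X''/2\ge6-9/4$, contradicting $X\le M$. The conclusion persists for nearby $g_n$ by continuity. ∎

The amplitudes $A_n,P_n$ will be carried by a *chain* of right triangles:
$$\hat p_n=i\epsilon_n\hat\jmath_{n-1},\qquad \hat\jmath_n=\hat\jmath_{n-1}+\hat p_n\qquad(1\le n\le M),$$
where $\hat\jmath_0\ne0$ and the $\epsilon_n$ are nonzero reals.

Fix $\rho>1$ with $\delta\rho^s\ge5K$. Suppose all $|\epsilon_n|$ equal $\epsilon_*$, and let $m$ be the least integer with $(1+\epsilon_*^2)^{m/2}>\rho$. Then $M=O_\rho(\epsilon_*^{-2})$ and $|\hat p_n|=O_\rho(\epsilon_*|\hat\jmath_0|)$. Since $s>1$, a small $\epsilon_*$ gives
$$|\hat\jmath_m|>\rho|\hat\jmath_0|,\qquad 9\sum_n|\hat p_n|^{2s}<|\hat\jmath_0|^{2s}.\tag{4}$$

Fix these $\epsilon_*$ and $M$. Set
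$$\kappa=\frac{\min(1,s-1)}{20M},\qquad \theta=\frac\kappa{10s},\qquad \theta'=\frac\theta{300},$$
and fix an even integer $r\ge24s/\theta'$.

## 4. The high frequencies

We construct a sequence of configurations and suppress its index. To avoid repeated extraction of subsequences, **all limits and asymptotic statements are taken along a fixed non-principal ultrafilter.** Every real sequence then has a limit in $[-\infty,\infty]$, and a sequence with finitely many values may be treated as constant. To prove a statement uniformly over a family, it suffices to treat an arbitrary sequence of its members. A single index will provide the final solution.

Constants may depend on all fixed choices, but not on the index.

### Nearly square sublattices

We use two approximation theorems.

- **Dirichlet's theorem in $\mathbb Z[i]$.** For $\sigma\notin\mathbb Q(i)$, the inequality $|\sigma-p/q|\le C|q|^{-2}$ has solutions $p,q\in\mathbb Z[i]$ with $|q|$ arbitrarily large.
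- **Simultaneous approximation of squares** [5]. For $E\in\mathbb C$ and $X\ge1$, some integer $1\le n\le X$ satisfies $\operatorname{dist}(n^2E,\mathbb Z[i])\le CX^{-1/25}$.

In both statements $C$ is absolute.

**Lemma 4.** *There is a sequence of lattices $\Lambda$ as in §2, with row spacing $Y$, and real-linear maps $L:\mathbb C\to\mathbb C$ with $L(\mathbb Z[i])\subset\Lambda$, such that*
$$Lx\cdot Lx'=J^2\,x\cdot x'+\operatorname{Re}(Exx').$$
*With $Q=|E|^{1/2}$, they satisfy*
$$Q\to\infty,\qquad Q\le J^\theta,\qquad Q=o(Y),$$
$$E=E_0+\eta,\qquad E_0\in\mathbb Z[i],\qquad |\eta|\le J^{-\theta'}.$$
*Moreover, $Lx/J\to\zeta x$ for some $\zeta$ of modulus one.*

*Proof.* Index the sequence by $N\to\infty$. Take a Dirichlet approximant $\sigma'=p/q$ to $N\tau$, with $|q|\ge e^N$.

The lattice $q\mathbb Z+p\mathbb Z$ has index $|q|^2\operatorname{Im}\sigma'$ in $\mathbb Z[i]$. Hence $\mathbb Z+\sigma'\mathbb Z$ contains $\omega\mathbb Z[i]$, where $\omega=\bar q\operatorname{Im}\sigma'$. Let $A$ be the real-linear map fixing $1$ and sending $\sigma'$ to $N\tau$. Then $L_1x=A(\omega x)$ maps $\mathbb Z[i]$ into $\mathbb Z+N\tau\mathbb Z$.

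Every positive symmetric form can be written as in the statement. Denote the parameters for $L_1$ by $J_1,E_1$. Then
$$|E_1|\lesssim|\omega|^2\|A-\mathrm{id}\|\lesssim N.$$
Also $E_1\ne0$, because an orientation-preserving conformal linear map fixing $1$ is the identity.

Let $n_0$ be the least positive integer with $n_0^2|E_1|\ge1$, and put $X=(n_0J_1)^{\theta/2}$. Apply the second approximation theorem to $n_0^2E_1$, obtaining $n_1\le X$. Set
$$n=n_0n_1\lceil X^{1/100}\rceil,\qquad L=nL_1,\qquad \Lambda=\mathbb Z+nN\tau\mathbb Z.$$
Then $J=nJ_1$ and $E=n^2E_1$. We obtain
$$|\eta|\lesssim X^{-1/50},\qquad X^{1/50}\le|E|\le X^3,\qquad |E|\lesssim Y^2/N.$$
Since $n_0J_1\le J\le(n_0J_1)^2$ and $A\to\mathrm{id}$, the claims follow. ∎

Put $\hat E=\lim E/|E|$ and $\hat\eta=\lim\eta/|\eta|$, reading $\eta/|\eta|$ as $1$ when $\eta=0$.

### Lattice points near a circle

Let $\hat h\in\mathbb Z[i]$ be such that $\zeta\hat h$ has nonzero real and imaginary parts. Put $h=L\hat h$ and $f_h(v)=v\cdot(h-v)$. Consider all sequences $v\in\Lambda$ with
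$$\operatorname{Re}v=O(Q^6),\qquad f_h(v)=O(Q^3).\tag{5}$$
Let $\mathcal A(\hat h)$ be the set of finite limits of $\operatorname{Re}v/Q^2$, and $\mathcal B_0(\hat h)$ the set of finite limits of $f_h(v)/Q^2$.

**Lemma 5.** *Each of these sets has at most four elements.*

*Proof.* We adapt Jarník's argument for lattice points on short arcs. By (5), $\operatorname{Im}v\,\operatorname{Im}(h-v)=O(JQ^6)$. Thus $v=v^0+O(Q^6)$, where $v^0=0$ or $v^0=i\operatorname{Im}h$.

For two such points with the same $v^0$, subtracting the values of $f_h$ gives
$$(v-v')\cdot(h-2v^0)=O(Q^{12}).$$
If they are distinct, they therefore lie in different rows, so $|v-v'|\ge Y$. Three points with the same $v^0$ span a triangle of area $O(Q^{18}/J)=o(1)$. Being points of $\Gamma$, they are collinear.

Along a line, $f_h$ is a quadratic polynomial in arclength with leading coefficient $-1$. So three collinear points at mutual distances at least $l$ satisfy $\max|f_h|\ge l^2/3$.

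Five elements of $\mathcal B_0$ would give three such points with $l\ge Y$ and $f_h=O(Q^2)$. Five elements of $\mathcal A$ would give three with $l\gtrsim Q^2$ and $f_h=O(Q^3)$. Both are impossible. ∎

Note that $\mathcal B_0(n\hat h)\supset n^2\mathcal B_0(\hat h)$ for positive integers $n$. For $x\in\mathbb Q(i)^\times$, define
$$\mathcal B(x)=\bigcup_{n\ge1,\ nx\in\mathbb Z[i]}n^{-2}\mathcal B_0(nx),$$
with $\mathcal B(x)=\emptyset$ if $\zeta x$ is real or imaginary. The union is directed. Hence $|\mathcal B(x)|\le4$ and $\mathcal B(nx)=n^2\mathcal B(x)$.

### Choice of the chain

For a chain, put $d_n=\operatorname{Re}(\hat E\hat\jmath_{n-1}\hat p_n)$.

**Lemma 6.** *There is a chain in $\mathbb Z[i]$ with the following properties, where $\hat h$ ranges over its sites $\hat\jmath_n,\hat p_n$.*

- **(C1)** *Inequalities (4) hold, and $\operatorname{Re}(\hat\eta\hat\jmath_{n-1}\hat p_n)>0$ for all $n$.*
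- **(C2)** *The sites are distinct, and each $\zeta\hat h$ has nonzero real and imaginary parts.*
- **(C3)** *$a\cdot d\ne0$ for $a\in\mathbb Z^M$ with $0<|a|\le20r$.*
- **(C4)** *If $c\in\mathbb Z^{M+1}$, $|c|\le20r$ and $|\sum c_n\hat\jmath_n|^2=\sum c_n|\hat\jmath_n|^2$, then $c$ is $0$, some $e_n$, or some $e_n-e_{n-1}$.*
- **(C5)** *$d_n\notin\mathcal B(\hat h)$ for all $n$ and $\hat h$.*

*Proof.* The conditions are invariant under positive integer dilations. It suffices to find $\hat\jmath_0\in\mathbb Q(i)^\times$ and $\epsilon\in\mathbb Q^M$.

*Condition (C1).* Take $\epsilon_n=(-1)^n\epsilon_*$ and $\arg(\hat\eta\hat\jmath_0^2)=\arctan\epsilon_*$. Then $\arg(\hat\eta\hat\jmath_n^2)=(-1)^n\arctan\epsilon_*$, and (C1) holds. It persists for $\hat\jmath_0$ in an open sector and $\epsilon$ in an open box.

*Conditions (C2)–(C4).* These hold outside the zero set of a nonzero polynomial $\mathcal P(\hat\jmath_0,\epsilon)$, homogeneous in the two real coordinates of $\hat\jmath_0$. This is clear for (C2). For (C3), consider the coefficient of $\epsilon_n$, where $n$ is the largest index with $a_n\ne0$.

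For (C4), put $F(x)=\sum_nc_n\prod_{l=1}^n(1+x_l)$. Suppose that $|F(i\epsilon)|^2=F(\epsilon_1^2,\dots,\epsilon_M^2)$ identically. Write $F=c_0+(1+x_1)F_1$ and compare powers of $\epsilon_1$. We find that $F_1$ satisfies the same identity, and that
$$c_0\operatorname{Im}F_1(i\epsilon)=0,\qquad c_0\big(c_0-1+2\operatorname{Re}F_1(i\epsilon)\big)=0.$$
If $c_0=0$, apply induction. Otherwise $F_1$ is the constant $(1-c_0)/2$, which must equal its own square. Thus $c=e_0$ or $c=e_1-e_0$.

*Condition (C5).* The abelian group $\mathbb Q(i)^\times$ is amenable. So it carries an invariant, finitely additive probability measure $\mathfrak m$ defined on all subsets. A line through $0$ has measure zero, since it has infinitely many disjoint multiplicative translates. An open sector has positive measure, since finitely many translates cover the group.

Inside our box, take a grid that is a product of $M$ sets of $G$ nonzero rationals. For all but a fraction $O(1/G)$ of its points, $\mathcal P(\cdot,\epsilon)$ is not identically zero. Its zero set is then a finite union of lines.

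Fix $n$ and one of the sites. For fixed $\epsilon$, the substitution $\hat\jmath_0\mapsto x=\hat h$ preserves $\mathfrak m$. In this variable,
$$d_n=\operatorname{Re}\big(\hat Ex^2\varrho(\epsilon)\big),$$
where $\varrho$, as a function of $\epsilon_n$, is a nonzero multiple of $\epsilon_n$, $1/\epsilon_n$ or $\epsilon_n/(1+i\epsilon_n)^2$.

For $x$ outside finitely many lines, $d_n$ is therefore a nonconstant rational function of $\epsilon_n$ of degree at most four, for every grid value of the other coordinates. It belongs to $\mathcal B(x)$ for at most sixteen values of $\epsilon_n$.

Hence the grid average of $\mathfrak m\{\hat\jmath_0:\text{one of (C2)–(C5) fails}\}$ is $O(1/G)$. For large $G$, this is less than the measure of our sector. ∎

Fix this chain. The *high sites* are $j_n=L\hat\jmath_n$ and $p_n=L\hat p_n$. They satisfy
$$j_n=j_{n-1}+p_n,\qquad |j_n|^2-|j_{n-1}|^2-|p_n|^2=2D_n+2\eta_n,\tag{6}$$
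where
$$D_n=\operatorname{Re}(E_0\hat\jmath_{n-1}\hat p_n)\in\mathbb Z,\qquad \eta_n=\operatorname{Re}(\eta\hat\jmath_{n-1}\hat p_n).$$
Note that $D_n/Q^2\to d_n\ne0$.

For a high site $h$, let $\beta_h$ be $\operatorname{Re}h$ minus a nearest integer. Put $\sigma_h=-2\beta_h(\operatorname{Re}h-\beta_h)$. Let $\Sigma$ consist of these finitely many sequences and the zero sequence.

## 5. The low frequencies

All low sites lie on the axis. For an exponent $\ell$ supported there, define its *defect* by
$$\operatorname{def}\ell=\Omega(\ell)-\pi(\ell)^2.$$

First choose fixed integers $t_1,\dots,t_M$, called *tuners*. We require the following for all $a,c\in\mathbb Z^M$ with $|a|,|c|\le20r$ and $c\ne0$.

- **(T1)** $c\cdot t\ne0$.
- **(T2)** If $a\ne0$, then $-(a\cdot d)/(c\cdot t)$ belongs to none of the sets $\mathcal A(\hat h)$ of the chain.
- **(T3)** If $c$ is not one of the $e_n$, then $\sum c_nt_n^2-(c\cdot t)^2\ne\lim(\sigma+2a\cdot D)$ for every $\sigma\in\Sigma$.

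By (C3) and Lemma 5, these requirements exclude finitely many proper algebraic sets. So they can be met. Fix $\gamma\in(0,1/2)$ such that the two sides in (T3) always differ by more than $3\gamma$. This is the $\gamma$ used in Proposition 1.

Let $\mathbb K$ be the countable field generated by the $d_n$ and by the finite limits of $\sigma/Q^2$ and $(\sigma+2a\cdot D)/Q$, for $\sigma\in\Sigma$ and $a\in\mathbb Z^M$. Choose $2M$ real numbers $\hat U_n,\hat W_n$ algebraically independent over $\mathbb K$. Put $\hat V_n=d_n/\hat U_n$.

There are integers satisfying
$$U_nV_n+t_n(U_n+V_n+W_n)=D_n,\qquad (U_n,V_n,W_n)/Q\to(\hat U_n,\hat V_n,\hat W_n).\tag{7}$$
To see this, drop the index $n$. Take $U=Q\hat U+O(1)$ and $V=D/U+O(1)$, with $U\equiv1$ and $V\equiv D$ modulo $t$. The equation then determines an integer $W=O(Q)$. Replacing $(U,V)$ by $(U+lt,V+l't)$ changes $W/Q$ by $-l\hat V-l'\hat U+o(1)$. These shifts are dense in $\mathbb R$, because $\hat U/\hat V$ is irrational. So the solution closest to the target satisfies (7).

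Define the *intermediate sites*
$$x_{n1}=W_n+U_n,\quad x_{n2}=W_n+V_n,\quad x_{n3}=W_n,\quad x_{n4}=W_n+U_n+V_n+t_n.$$
Together with the tuners, they form a set $\mathcal L$ of $5M$ distinct *low sites*. By (7), the exponent
$$\ell_n=e_{x_{n1}}+e_{x_{n2}}+e_{t_n}-e_{x_{n3}}-e_{x_{n4}}$$
has charge one, momentum zero and energy $-2D_n$. By (6),
$$R_n=e_{j_n}-e_{j_{n-1}}-e_{p_n}+\ell_n$$
has charge zero, momentum zero and energy $2\eta_n=o(1)$.

**Lemma 7.** *Let $\ell\in\mathbb Z^{\mathcal L}$ with $|\ell|\le7r$.*

**(a)** *If $\operatorname{def}\ell=o(Q^2)$, the restriction of $\ell$ to the intermediate sites is $0$ or some $e_x$.*

**(b)** *If $|\operatorname{def}\ell-\sigma|<2\gamma$ for some $\sigma\in\Sigma$, then $\ell=\sum a_n\ell_n$ or $\ell=\sum a_n\ell_n+e_q$, with $a\in\mathbb Z^M$ and $q\in\mathcal L$. If $\sigma=0$, then $a=0$.*

**(c)** *Suppose $\ell\ne0$ has charge zero and $z^\ell z_k\bar z_{k+\pi(\ell)}$ is resonant. Then either $\operatorname{Re}k=O(Q)$, or $\operatorname{Re}k/Q^2$ has a finite limit outside all the sets $\mathcal A(\hat h)$ of the chain.*

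*Proof.* Write uniquely $\ell=\sum a_n\ell_n+\mu+c$, where $\mu$ is supported on the sites $x_{n1},x_{n2},x_{n3}$, and $c$ on the tuners.

In (a) and (b), $\lim Q^{-2}\operatorname{def}\mu$ belongs to $\mathbb K$. This limit is a quadratic form in the $\hat U_n,\hat V_n,\hat W_n$. By algebraic independence, it can contain only the monomials $\hat U_n\hat V_n$.

The vanishing of cross terms shows that $\mu$ is supported in a single block $n$. Let its entries be $\mu_1,\mu_2,\mu_3$, with sum $\mu_0$. The other coefficients give
$$\mu_0,\mu_1,\mu_2\in\{0,1\},\qquad \mu_1(1-\mu_0)=\mu_2(1-\mu_0)=0.$$
So $\mu$ is zero, a unit vector, or $e_{x_{n1}}+e_{x_{n2}}-e_{x_{n3}}=e_{x_{n4}}+\ell_n-e_{t_n}$. After changing $a$ and $c$, we have
$$\ell=\sum a_n\ell_n+c\qquad\text{or}\qquad \ell=\sum a_n\ell_n+e_x+c,$$
with $x$ intermediate. In both cases $Q^{-2}\operatorname{def}\ell\to-2a\cdot d$. Condition (C3) now gives (a) and the last assertion of (b).

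For the rest of (b), the first form has
$$\operatorname{def}\ell=-2a\cdot D+\sum c_nt_n^2-(c\cdot t)^2,$$
so (T3) forces $c=0$ or $c=e_n$. The second form has
$$\operatorname{def}\ell=-2a\cdot D-2x(c\cdot t)+O(1).$$
Since $\lim x/Q\notin\mathbb K$, this forces $c\cdot t=0$. Thus $c=0$ by (T1).

In (c), resonance means $|\operatorname{def}\ell-2\pi(\ell)\operatorname{Re}k|<\gamma$. By (b), $\pi(\ell)\ne0$. Use the original decomposition of $\ell$.

- If $\mu\ne0$, then $|\pi(\ell)|\gtrsim Q$, so $\operatorname{Re}k=O(Q)$.
- If $\mu=0$ and $a=0$, then $\operatorname{Re}k=O(1)$.
- If $\mu=0$ and $a\ne0$, then $\operatorname{Re}k/Q^2\to-(a\cdot d)/(c\cdot t)$, and (T2) applies. ∎

**Lemma 8.** *The limit $\hat\psi_n=\lim Q^4\psi[z^{\ell_n}]$ is finite and nonzero. If $\mu$ has degree below $r$ and is $z^{\ell_n}$ times a product of tuner actions, then $\psi[\mu]=O(Q^{-4})$.*

*Proof.* Insert $u=\Psi(z)$ in the one-dimensional equation and compare coefficients. For a monomial $\mu$ in low variables with exponent $\ell$, this gives
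$$(\operatorname{def}\ell)\,\psi[\mu]=\sum_{\mu=\mu_1\bar\mu_2\mu_3}\psi[\mu_1]\overline{\psi[\mu_2]}\psi[\mu_3]+\sum_{\mu'}O(1)\,\psi[\mu'].\tag{8}$$
In the last sum, $\mu/\mu'$ is a nonconstant product of actions.

If $\ell$ has at least two nonzero intermediate entries, Lemma 7(a) and (8) give $\psi[\mu]=O(Q^{-2})$. For the monomials in the statement, every factorization puts at least two of the four intermediate variables in the same factor. The right side of (8) is therefore $O(Q^{-2})$. Since $\operatorname{def}\ell_n=-2D_n$, the bound follows.

For distinct sites, (8) gives $\psi[z_az_b\bar z_c]=-1/((a-c)(b-c))$. Applying it once more yields
$$\psi[z^{\ell_n}]=\frac1{D_n}\sum\frac1{(a-c)(b-c)}.$$
The sum has nine terms: $\{a,b\}$ is a pair from one of the sets $\{x_{n1},x_{n2},t_n\}$ and $\{x_{n3},x_{n4}\}$, and $c$ belongs to the other. Passing to the limit and dropping $n$, we find
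$$\hat\psi=-\frac{\hat U^2+\hat U\hat V+\hat V^2}{\hat U^2\hat V^2\,\hat W(\hat W+\hat U+\hat V)}\ne0.\qquad∎$$

## 6. The resonant monomials

Let $S$ be the set of high and low sites. Modes outside $S$ are called *normal*, and their variables are written $y_k$.

An *exchange monomial* is a resonant monomial $z^\ell y_k\bar y_{k+\pi(\ell)}$ of degree at most $r$, where $\ell\ne0$ is a low exponent of charge zero. Call a normal mode $k$ *regular* if it occurs in no exchange monomial.

For a high site $h$ and $q\in\mathcal L$, define the normal modes
$$h^\flat=\operatorname{Re}h-\beta_h,\qquad h^q=h-h^\flat+q.$$
Suppose $\beta_h=O(Q^2/J)$. An exchange monomial containing $y_{h^q}$ then has energy $\operatorname{def}(\ell+e_q)+o(1)$. By Lemma 7(b), the only such monomials are
$$z_{q'}\bar z_q\,y_{h^q}\bar y_{h^{q'}},\qquad q'\in\mathcal L\setminus\{q\}.\tag{9}$$
The mode $h^\flat$ is regular by Lemma 7(c).

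**Proposition 9.** *The monomials of $Z$ have the following properties.*

**(a)** *If there is no normal factor, the exponent is an integer combination of the $R_n$.*

**(b)** *No monomial has exactly one normal factor.*

**(c)** *Suppose there are exactly two normal factors, both conjugated, and at most one high factor. Up to low actions, the monomial is then*
$$\Pi=z_hz^\ell\bar y_k\bar y_{k'},$$
*where $h$ is high and $\ell$ is low with charge one. There are $O(J)$ such $\Pi$. Each has one of these types:*

- **(i)** *$z^\ell$ contains at least seven intermediate factors.*
- **(ii)** *$\ell=\ell_n$ for some $n$, and $h,k,k'$ satisfy the hypotheses of Lemma 2.*
- **(iii)** *$\ell$ is outside the span of the $\ell_n$, and $k,k'$ are regular.*
- **(iv)** *$\beta_h=O(Q^2/J)$ and $\Pi=z_hz_q\bar y_{h^q}\bar y_{h^\flat}$ for some $q\in\mathcal L$.*

*Proof.* For (a) and (b), we may assume that the monomial is $z^\nu$ or $z^\nu\bar y_k$, up to actions, with $\nu$ supported on $S$. Add multiples of the $R_n$ to remove the entries of $\nu$ at the $p_n$. This preserves charge and momentum, and changes the energy by $o(1)$.

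At order $J^2$, resonance gives the equation in (C4). Hence, modulo the $R_n$, the exponent $\nu$ is $\ell$ or $e_h+\ell$, with $h$ high, $\ell$ low and $|\ell|\le7r$.

In (a), zero momentum excludes the second form. Lemma 7(b) and zero charge then give $\ell=0$.

In (b), the first form gives $\ell=e_q$ by Lemma 7(b), so $k=q$. The second gives $2\pi(\ell)\operatorname{Re}h=O(Q^2)$, so $\pi(\ell)=0$ and $k=h$. Neither mode is normal.

For (c), suppose first that there is no high factor. Then $|k|,|k'|=O(Q)=o(Y)$, so all modes lie on the axis. Proposition 1(2) excludes this. A single conjugated high factor is excluded by its energy. So the monomial has the stated form.

For fixed $h$ and $\ell$, we have $k'=h+\pi(\ell)-k$. Resonance allows $O(1)$ values of $k$ in each of $O(J)$ rows, which proves the count. With $v=k-\pi(\ell)=h-k'$, it reads
$$\big|2f_h(v)-2\pi(\ell)\operatorname{Re}v+\operatorname{def}\ell\big|<\gamma.\tag{10}$$

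*Suppose $\ell=\sum a_n\ell_n$.* The $a_n$ are integers with sum one. Either $|a|\ge3$, giving type (i), or $\ell=\ell_n$.

In the latter case, (10) gives $k\cdot k'=f_h(k)=f_h(k')=D_n+O(1)$. By (C5), both $|\operatorname{Re}k|$ and $|\operatorname{Re}k'|$ are at least $Q^6$. Neither mode lies on the axis, since that would give $|k\cdot k'|\ge Q^{12}$. This is type (ii).

*Suppose $\ell$ is outside the span.* If both modes are regular, we have type (iii). Otherwise we may assume that $k$ is not regular.

By Lemma 7(c), $\operatorname{Re}v=O(Q^2)$. Equation (10) gives $f_h(v)=O(Q^3)$, so $\lim\operatorname{Re}k/Q^2\in\mathcal A(\hat h)$. Lemma 7(c) therefore forces $\operatorname{Re}v=O(Q)$, and then $f_h(v)=O(Q^2)$.

It follows that $\operatorname{Im}v$ is within $O(Q)$ of $0$ or $\operatorname{Im}h$. Since $Q=o(Y)$, it equals one of these values. Consequently $\operatorname{Re}v=O(Q^2/J)$.

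If $\operatorname{Im}v=0$, then $v=0$ and $k'=h$, which is not normal. Thus $k'=h^\flat$ and $\operatorname{Re}v=\beta_h$. Equation (10) now gives $|\operatorname{def}\ell-\sigma_h|<2\gamma$.

By Lemma 7(b), $\ell=\sum a_n\ell_n+e_q$, and the charge gives $\sum a_n=0$. If $a\ne0$, then $|a|\ge2$ and we have type (i). If $a=0$, we have type (iv). ∎

Let $Z_0$ be the part of $Z$ depending only on actions. By (a), the restriction of $Z$ to $S$ is
$$Z_0+\sum_n2\operatorname{Re}\big(G_n\,z_{j_n}\bar z_{j_{n-1}}\bar z_{p_n}\big)+\{\text{terms with at least four high factors}\},\tag{11}$$
where $G_n$ depends only on low variables. Lemmas 2 and 8 give
$$G_n=2Q^{-4}\big(\hat\psi_n+o(1)\big)z^{\ell_n},\tag{12}$$
provided the tuner actions are $o(1)$ and the intermediate actions are $o(Q^{-4})$. Under the same conditions, the total factor multiplying $z_h\bar y_k\bar y_{k'}$ in type (ii) is $O(Q^{-4}|z^{\ell_n}|)$.

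## 7. Choice of amplitudes

For actions $I$ supported on $\mathcal L$, define the shifted frequencies
$$\lambda_k(I)=|k|^2+\partial_{I_k}Z_0(I)=|k|^2+2\sum_qI_q-I_k+O(|I|^2).\tag{13}$$
The remainder is a polynomial with coefficients bounded uniformly in $k$.

### Making the chain resonant

If $|\eta|\ge J^{-3\kappa/2}$, put $\alpha_0=J^{-2\kappa}$. Otherwise put $\alpha_0=J^{-\kappa}$. Thus either $\alpha_0=o(|\eta|)$ or $|\eta|=o(\alpha_0)$. In both cases, $\alpha_0Q^4\to0$ and $\alpha_0Q^{2s}\to0$.

Take a fixed vector $\xi\in(0,\infty)^{\mathcal L}$ with $\ell_n\cdot\xi=0$ for all $n$. For $\alpha\in[\alpha_0,2\alpha_0]$, set $I_x=\alpha\xi_x$ at the intermediate sites. Determine the tuner actions by
$$R_n\cdot\lambda(I)=0\qquad(1\le n\le M).\tag{14}$$

By (13), these equations read $\ell_n\cdot I=2\eta_n+O(|I|^2)$. The implicit function theorem gives a solution with
$$I_{t_n}=2\eta_n+\alpha\xi_{t_n}+O(|\eta|^2+\alpha^2),\qquad \frac{dI}{d\alpha}=\xi+o(1).\tag{15}$$
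Its derivatives of every fixed order are bounded. By (C1), the tuner actions are positive and comparable to $\max(|\eta|,\alpha)$.

Put
$$g=Q^{-4}\alpha^2\max(|\eta|,\alpha)^{1/2}.$$
By (12) and (15), $|G_n|/g$ tends to a positive number $g_n$, uniformly in $\alpha$. This number depends continuously on the five entries of $\xi$ in block $n$. It is homogeneous in them, of degree $2$ or $5/2$ in the two cases.

Scale each block so that $g_n=\sqrt{\min(n,2m-n)}$. Then perturb $\xi$ slightly, keeping $\ell_n\cdot\xi=0$, so that Lemma 3 still applies and
$$\ell\cdot\xi\ne0\quad\text{for every }\ell\in\mathbb Z^{\mathcal L}\text{ with }|\ell|\le r\text{ outside the span of the }\ell_n.\tag{16}$$

### Removing the competing resonances

To a monomial of type (iii), associate the scalar
$$\mathcal M=\lambda_k+\lambda_{k'}-\lambda_h-\ell\cdot\lambda.$$

For each $h$ occurring in type (iv), let $m_{qq'}(I)=2+O(|I|)$ be the polynomial in low actions multiplying (9) in $Z$. Associate to $h$ the $5M\times5M$ matrix
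$$\mathcal M_{qq}=\lambda_{h^q}+\lambda_{h^\flat}-\lambda_h-\lambda_q,\qquad \mathcal M_{qq'}=I_q\,m_{qq'}(I)\quad(q\ne q').$$

**Lemma 10.** *There is $\alpha\in[\alpha_0,2\alpha_0]$ for which all these scalars and matrices satisfy*
$$\|\mathcal M^{-1}\|\lesssim\Theta:=J\alpha_0^{-2}.$$

*Proof.* For a scalar, (13) and (15) give $d\mathcal M/d\alpha=\ell\cdot\xi+o(1)$. By (16), the set where $|\mathcal M|<\alpha_0^2/J$ has measure $O(\alpha_0^2/J)$. There are $O(J)$ scalars, so their exceptional sets have total measure $O(\alpha_0^2)$.

For a matrix, let $\mathbf 1$ denote the column of ones. We have
$$\mathcal M=\operatorname{diag}(\sigma_h+2q\beta_h)+\operatorname{diag}(I_q)\,(2\mathbf 1\mathbf 1^{\mathsf T}-\mathrm{Id})+O(|I|^2).$$
Here $q\beta_h\to0$. If $\lim\sigma_h\ne0$, the inverse is bounded.

Otherwise $\mathcal M=o(1)$, while $d\mathcal M/d\alpha$ tends to the invertible real matrix $\operatorname{diag}(\xi_q)(2\mathbf 1\mathbf 1^{\mathsf T}-\mathrm{Id})$. Higher derivatives are bounded. With $p=5M$, Leibniz's rule shows that the $p$-th derivative of $\operatorname{Re}\det\mathcal M$ is bounded away from zero.

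Recall the standard sublevel estimate: if $|f^{(p)}|\ge c>0$ on an interval, then $\{|f|\le\varepsilon^p\}$ has measure $O(\varepsilon)$. Thus $|\det\mathcal M|\ge\alpha_0^{2p}$ outside a set of measure $O(\alpha_0^2)$. There, Cramer's rule gives $\|\mathcal M^{-1}\|\lesssim\alpha_0^{-10M}\le J$.

The number of matrices is bounded, so the total excluded measure is $o(\alpha_0)$. ∎

Fix this $\alpha$, the corresponding actions $I_q$, and the frequencies $\lambda_k=\lambda_k(I)$.

## 8. Proof of the theorem

Put
$$b=\frac\delta{2|j_0|^s},\qquad T=\frac{T_*}{gb},$$
with $T_*$ from Lemma 3. Since $b$ is comparable to $J^{-s}$ and $g\ge J^{-6\kappa}$, our choices give
$$\Theta b=o(g),\qquad b/g=o(\alpha),\qquad \alpha^{7/2}=o(g),\qquad T\le J^{2s}.\tag{17}$$

Choose $z(0)$ as follows. At the low sites take $|z_q(0)|^2=I_q$, with phases making every $G_n$ positive. Take $z_{j_0}(0)=b$ and $z_{p_n}(0)=3b$. Set all other variables to zero.

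By (2), the datum $u(0)=\Phi(z(0))$ is smooth. Let $u$ be its global solution, and put $z=\Phi^{-1}(u)$ for as long as this is defined.

Use the weight $w(k)=(1+|k|J^{-4s})^2$. We argue by continuity, on the largest initial subinterval of $[0,T]$ where
$$|z_h|\le4b\ \ (h\text{ high}),\qquad \big||z_q|^2-I_q\big|\le b\ \ (q\in\mathcal L),\qquad \|y\|_w\le J^{-8s}.\tag{18}$$
On this interval, Cauchy–Schwarz gives $\|y\|_{\ell^1}\lesssim J^{4s}\|y\|_w\le J^{-4s}$. Hence $\|z\|_{\ell^1}\lesssim J^{-\theta'/2}$, so $z$ stays well inside the domain of $\Phi$. Our choice of $r$ gives
$$\|X_{\mathcal R}(z)\|_w\lesssim J^{-12s}.$$

### Step 1: the modes in $S$

By Proposition 9(b), the normal variables and the remainder contribute $O(J^{-12s})$ to the equations on $S$.

For a low site, (11) and (12) give $\frac d{dt}|z_q|^2=O(gb^3)$. Thus
$$|z_q(t)|^2-I_q=O(b^2),$$
which improves the second bound in (18). It follows that
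$$i\dot z_k=\lambda_kz_k+O(b^2)\qquad(k\in S).\tag{19}$$

For low $q$, this gives $z_q(t)=e^{-i\lambda_qt}z_q(0)+O(b/g)$. By (12) and (17),
$$G_n(t)=g\,e^{-i(\ell_n\cdot\lambda)t}\big(g_n+o(1)\big).$$

Write
$$z_{j_n}=b\,e^{-i\lambda_{j_n}t}A_n(gbt),\qquad z_{p_n}=b\,e^{-i\lambda_{p_n}t}P_n(gbt).$$
By (14), the phases in the coupling terms of (11) cancel exactly. The remaining errors in the high equations are $O(b^3)=o(gb^2)$.

Hence $(A,P)$ solves (3) up to $o(1)$, on a time interval of length at most $T_*$. By Gronwall's inequality, it stays within $o(1)$ of the solution in Lemma 3. This improves the first bound in (18).

### Step 2: the normal modes

Put $\mathcal N=\|y\|_w^2$. The remainder contributes $O(J^{-12s}\sqrt{\mathcal N})$ to $\dot{\mathcal N}$. The following terms of $Z$, with their conjugates, contribute $O(gb\,\mathcal N)$.

- Terms with at least three normal factors contribute $O(\|y\|_{\ell^1}\mathcal N)$.
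- Terms whose only normal factors are $y_k\bar y_{k'}$ enter with the factor $w(k)^2-w(k')^2$. Since $|k-k'|\lesssim J$, they contribute $O(J^{1-4s}\mathcal N)$.
- Terms with $\bar y_k\bar y_{k'}$ and at least two high factors contribute $O(b^2\mathcal N)$.
- Terms of type (i) contribute $O(b\alpha^{7/2}\mathcal N)$.
- Terms of type (ii) contribute $O(gb\,\mathcal N)$, by the bound following (12).

For the quadratic terms we used Cauchy–Schwarz: once the factors in $S$ are fixed, $k$ and $k'$ determine each other.

By Proposition 9, only types (iii) and (iv) remain. Collect their monomials in a vector $\boldsymbol\Pi$. For each $h$ of type (iv), include all $q\in\mathcal L$. Replacing the low actions in the coefficients by their initial values, we obtain
$$\dot{\mathcal N}=\operatorname{Re}(\mathbf c\cdot\boldsymbol\Pi)+O\big(gb\,\mathcal N+J^{-12s}\sqrt{\mathcal N}\big).\tag{20}$$
Here $\mathbf c$ is a constant vector with bounded entries, the pairing is bilinear, and $\|\boldsymbol\Pi\|_{\ell^1}\lesssim b\mathcal N$.

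By Proposition 9, $i\dot y_k$ is the sum of $\lambda_ky_k$, the terms coming from exchange monomials, and an error of $\ell^2$ norm $O(b\sqrt{\mathcal N}+J^{-12s})$. For regular $k$ there are no exchange terms. For the modes $h^q$, they are given by (9).

Differentiating $\boldsymbol\Pi$ and using (19), we therefore get
$$\dot{\boldsymbol\Pi}=i\boldsymbol{\mathcal M}\boldsymbol\Pi+\mathbf e,\qquad \|\mathbf e\|_{\ell^1}\lesssim b^2\mathcal N+bJ^{-12s}\sqrt{\mathcal N}.$$
The constant matrix $\boldsymbol{\mathcal M}$ is block diagonal, and its blocks are the scalars and matrices of Lemma 10.

Define
$$\widetilde{\mathcal N}=\mathcal N-\operatorname{Re}\big(\mathbf c\cdot(i\boldsymbol{\mathcal M})^{-1}\boldsymbol\Pi\big).$$
The correction is $O(\Theta b\,\mathcal N)=o(\mathcal N)$, and its derivative cancels the first term of (20). Since $\Theta b=o(g)$,
$$\frac d{dt}\widetilde{\mathcal N}\lesssim gb\,\widetilde{\mathcal N}+J^{-12s}\sqrt{\widetilde{\mathcal N}},\qquad \widetilde{\mathcal N}(0)=0.$$

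As $gbT=T_*$, Gronwall's inequality gives
$$\|y\|_w\lesssim TJ^{-12s}\le J^{-10s}.$$
This improves the third bound in (18). All the estimates therefore hold on the whole of $[0,T]$.

### Step 3: the Sobolev norms

Proposition 1(3) gives $\|u(t)\|_s=(1+o(1))\|z(t)\|_s$ on $[0,T]$.

The low sites contribute $O(|\eta|+\alpha Q^{2s})=o(1)$ to $\|z(0)\|_s^2$. By (4),
$$\|u(0)\|_s\le\sqrt2\,b|j_0|^s+o(1)=\frac\delta{\sqrt2}+o(1).$$
At time $T$, Lemma 3, Step 1 and (4) give
$$\|u(T)\|_s\ge(1-o(1))\,\frac b2\min_{n\ge m}|j_n|^s\ge(1-o(1))\,\frac{\delta\rho^s}4.$$

Since $\delta\rho^s\ge5K$, some member of the sequence satisfies $\|u(0)\|_s<\delta$ and $\|u(T)\|_s>K$. ∎

## References

1. J. Bernier, N. Camps, *Long time stability for cubic nonlinear Schrödinger equations on non-rectangular flat tori*, arXiv:2402.04122.
2. H. Brezis, T. Gallouët, *Nonlinear Schrödinger evolution equations*, Nonlinear Anal. 4 (1980).
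3. X. Chen, *Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus*, arXiv:2611.24906.
4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
5. R. J. Cook, *On the fractional parts of a set of points II*, Pacific J. Math. 45 (1973).
6. E. Faou, L. Gauckler, C. Lubich, *Sobolev stability of plane wave solutions to the cubic nonlinear Schrödinger equation on a torus*, arXiv:1109.2407.
7. E. Faou, L. Gauckler, C. Lubich, *Plane wave stability of the split-step Fourier method for the nonlinear Schrödinger equation*, arXiv:1306.0656.
8. F. Giuliani, M. Guardia, *Sobolev norms explosion for the cubic NLS on irrational tori*, Nonlinear Anal. 220 (2022), 112865.
9. B. Grébert, T. Kappeler, *The Defocusing NLS Equation and Its Normal Form*, EMS, 2014.
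10. M. Guardia, Z. Hani, E. Haus, A. Maspero, M. Procesi, *Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite-gap tori for the 2D cubic NLS equation*, arXiv:1810.03694.
11. M. Guardia, V. Kaloshin, *Growth of Sobolev norms in the cubic defocusing nonlinear Schrödinger equation*, J. Eur. Math. Soc. 17 (2015).
12. S. Kuksin, J. Pöschel, *Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schrödinger equation*, Ann. of Math. 143 (1996).
13. A. Maspero, *Tame majorant analyticity for the Birkhoff map of the defocusing nonlinear Schrödinger equation on the circle*, Nonlinearity 31 (2018).
14. G. Staffilani, B. Wilson, *Stability of the cubic nonlinear Schrödinger equation on an irrational torus*, arXiv:1806.01635.
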